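\documentclass[12pt, reqno]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\AJ}{\mathcal A}
\newcommand{\Sym}{\mathcal S}

\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\pisys}{sys\pi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\begin{document}

\title[Loewner's inequality in dimension three]
{Loewner's torus inequality fails in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


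\begin{abstract}
We construct a real-analytic metric on the 3-torus whose systolic ratio
is larger than that of every flat 3-torus.  Thus C.~Loewner's theorem
does not extend to dimension three, and the stable systole in
M.~Gromov's optimal inequality cannot be replaced by the homotopy
systole.  The metric is assembled from flat hexagonal slabs and pieces
of the round projective space.  We also prove that Loewner's inequality
does hold in a H\"older neighborhood of the critical flat torus, in all
dimensions in which the Hermite constant is known.
\end{abstract}

\maketitle

\tableofcontents

\section{Loewner's inequality and its stable version}

Systolic geometry began around 1949 with a theorem of C.~Loewner,
reported in \cite{Pu}.  Write $\pisys_1(g)$ for the length of a shortest
noncontractible loop of a Riemannian metric $g$.  The theorem states
that on the 2-torus one always has
\begin{equation}
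\label{loewner}
\pisys_1(g)^2 \leq \tfrac{2}{\sqrt3}\,\area(g),
\end{equation}
with equality for the flat hexagonal metric.  In other words, the
\emph{systolic ratio} $\pisys_1(g)^n/\vol_n(g)$ of the torus $\T^n$ is
maximized by a flat metric when $n=2$.

Among flat metrics on $\T^n$, the largest systolic ratio is
$\gamma_n^{n/2}$, where $\gamma_n$ is the Hermite constant, cf.\
formula~\eqref{hermite}.  It is attained by the critical lattices, that
is, by the densest lattice packings of balls.  The natural question is
whether every metric $g$ on $\T^n$ satisfies
\begin{equation}
\label{question}
\pisys_1(g)^n \leq \gamma_n^{\frac n2}\,\vol_n(g)\quad ?
\end{equation}
The main evidence in favor of \eqref{question} is that it becomes a
theorem when the homotopy systole is replaced by the stable systole
$\stsys_1(g)$ of formula~\eqref{stable}.  This was deduced by M.~Gromov
\cite[pp.~259--260]{Gr3} from the work of D.~Burago and S.~Ivanov
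\cite{BI94, BI95}.

\begin{theorem}[M. Gromov]
\label{gromov}
For every metric $g$ on $\T^n$,
\begin{equation}
\label{big}
\stsys_1(g)^n \leq \gamma_n^{\frac n2}\,\vol_n(g).
\end{equation}
\end{theorem}

On a torus one has $\stsys_1\le\pisys_1$.  The two invariants agree for
flat metrics, and for all metrics in dimension two.

We show in Section~\ref{first} that the answer to \eqref{question} is
negative already for $n=3$.  Section~\ref{second} contains a positive
result for nearly flat metrics.  The tool behind the counterexample is a
distance-nonincreasing map from the universal cover of the torus to a
round 3-sphere, which turns certain deck transformations into the
antipodal map.  Such a map bounds the length of a homotopy class from
below, without giving the same bound for its stable norm.  Earlier work
is reviewed after the statement of each theorem.

\section{The 3-torus and first theorem}
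\label{first}

By a theorem of Gauss, the critical lattice in $\R^3$ is the
face-centered cubic one, and
\[
\gamma_3^{\frac32}=\sqrt2=1.41421\ldots,
\]
cf.\ \cite[Chapter~1]{CS}.

\begin{theorem}
\label{main}
There is a real-analytic metric $g$ on $\T^3$, invariant under a free
action of $\T^2$, such that
\begin{equation}
\label{mainineq}
\pisys_1(g)^3 > 1.418\,\vol_3(g) > \gamma_3^{\frac32}\,\vol_3(g).
\end{equation}
In particular, no flat metric maximizes the systolic ratio of $\T^3$.
\end{theorem}

The metric has the form
\begin{equation}
\label{metric}
g_\phi=\cos^2\phi(t)\,dx^2+\sin^2\phi(t)\,dy^2+dt^2,
\end{equation}
where $\phi$ is a periodic function.  Before smoothing, $\phi$ rests
alternately at the values $\frac\pi6$ and $\frac\pi3$, and moves between
them with speed $\pi$.  The proof consists of Section~\ref{sphere} and
the first half of Section~\ref{proofs}, which can be read independently
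of the rest.

Besides the torus, nine closed 3-manifolds carry flat metrics.  C.~El
Mir and J.~Lafontaine \cite{EL1, EL2} proved that each of these nine has
a metric whose systolic ratio exceeds that of all its flat metrics.
Theorem~\ref{main} settles the remaining case.

\begin{corollary}
There is no closed 3-manifold whose systolic ratio is maximized by a
flat metric.
\end{corollary}

S.~Ivanov and M.~Katz \cite{IK} extended Theorem~\ref{gromov} to closed
$n$-manifolds $X$ with first Betti number $b\geq1$, in the form
\begin{equation}
\label{ik}
\deg(\AJ_X)\,\stsys_1(g)^b\leq\gamma_b^{\frac b2}\,\vol_n(g).
\end{equation}
Here $\AJ_X:X\to\T^b$ is the Abel-Jacobi map.  Its generalized degree
$\deg(\AJ_X)$ is the infimal volume of a cycle homologous, in the
maximal free abelian cover of $X$, to the lift of a regular fiber.

\begin{corollary}
For $b=3$, inequality \eqref{ik} becomes false if $\stsys_1$ is replaced
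by $\pisys_1$, both on $X=\T^3$ and on $X=\T^3\times S^m$ for every
$m\geq2$.
\end{corollary}

\begin{proof}
The case of $\T^3$ is Theorem~\ref{main}.  Take the product of that
metric with a round $S^m$.  The systole is unchanged, and the volume is
multiplied by $\vol_m(S^m)$.  The generalized degree equals
$\vol_m(S^m)$, because the projection $\R^3\times S^m\to S^m$ is
1-Lipschitz.
\end{proof}

\begin{remark}
We do not determine the optimal systolic ratio of $\T^3$, and we do not
settle question \eqref{question} for any $n\geq4$.
\end{remark}

The systolic ratio of $\T^n$ is bounded, by Gromov's theorem \cite{Gr1}
on essential manifolds.  Other proofs, with better constants, were given
by L.~Guth \cite{Gu} and K.~Nakamura \cite{Na}; see also the survey
\cite{CK}.  The question whether the optimal metric on $\T^3$ is flat is
recorded as open in \cite[Section~1.1]{EL2}.

The idea of inserting pieces of constant positive curvature, so that a
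deck transformation acts as an antipodal map, is not new.  It appears in
C.~Bavard's extremal Klein bottle \cite{Bav}, and it underlies the
constructions of \cite{EL1, EL2}, which are the closest earlier work.
In those examples the transformation is a glide reflection or a screw
motion.  Its displacement in the flat metric is not constant, and volume
is saved where the displacement is larger than necessary.  A translation
leaves no such room.  In our example the saving comes instead from
alternating between two different hexagonal metrics on the same
2-torus, and the spherical pieces serve to pass from one to the other.

\section{Second theorem: the case of nearly flat metrics}
\label{second}

No small perturbation of the face-centered cubic torus violates
\eqref{question}.  We prove this for a class of lattices containing all
those known to be critical in dimensions $n\geq 2$.

\begin{definition}
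A lattice $L\subset\R^n$, $n\geq2$, is \emph{rooted} if the set of its
shortest nonzero vectors contains an irreducible root system of rank
$n$.
\end{definition}

\begin{theorem}
\label{local}
Let $L\subset\R^n$ be a rooted lattice, let $g_0$ be the flat metric of
$\R^n/L$, and let $0<\alpha<1$.  There is an $\epsilon>0$ such that
every smooth metric $g$ with $\|g-g_0\|_{C^\alpha}\leq\epsilon$
satisfies
\begin{equation}
\label{localineq}
\frac{\pisys_1(g)^n}{\vol_n(g)}\leq\frac{\pisys_1(g_0)^n}{\vol_n(g_0)}.
\end{equation}
Equality holds only if $g$ is isometric to a constant multiple of $g_0$.
\end{theorem}

The proof is given at the end of Section~\ref{proofs}.  Note that the
hypothesis involves no bound on the curvature, or even on the first
derivatives, of the metric.

\begin{example}
For $2\leq n\leq8$ the root lattices $A_2$, $A_3$, $D_4$, $D_5$, $E_6$,
$E_7$, $E_8$ are critical \cite{CS}.  The lattice
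$\Lambda_9=E_8+\Z(e_1+e_9)$ is critical by the computation of M.~Dutour
Sikiri\'c and W.~van Woerden \cite{DW}.  Its shortest vectors include
the system $\{\pm e_i\pm e_j\}$ of type $D_9$.  The Leech lattice is
critical by a theorem of H.~Cohn and A.~Kumar \cite{CKu}.  In the usual
coordinates, its shortest vectors include the system
$\{\sqrt2(\pm e_i\pm e_j)\}$ of type $D_{24}$.  All these lattices are
therefore rooted.
\end{example}

\begin{corollary}
For $2\leq n\leq9$ and for $n=24$, inequality \eqref{question} holds for
all smooth metrics in a $C^\alpha$-neighborhood of the critical flat
torus listed above.
\end{corollary}

Restricted to flat metrics, Theorem~\ref{local} is a case of Voronoi's
theorem that a perfect eutactic lattice is a local maximum of the
packing density \cite{Vo}.  For the local systolic theory of Zoll
metrics, such as the round $\R P^n$, see \cite{APB, AB}.  There all
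geodesics are closed and have the same length.  On a flat torus, by
contrast, the shortest loops point in only finitely many directions.

\section{Lattices, Hermite constant and root systems}
\label{lattices}

Let $\lambda_1(L)$ be the length of a shortest nonzero vector of a
lattice $L$ in a normed space.  The Hermite constant is given by
\begin{equation}
\label{hermite}
\gamma_n^{\frac n2}=\max_{L}\frac{\lambda_1(L)^n}{\vol_n(\R^n/L)},
\end{equation}
where $L$ runs over the lattices of Euclidean $\R^n$.  The stable norm
$\|\cdot\|$ of a class in $H_1(X,\R)$ is the infimum of
$\sum|r_i|\,{\rm length}(c_i)$ over the real Lipschitz cycles
$\sum r_ic_i$ in the class.  If $H_1(X,\Z)_\R$ denotes the image of
integral homology in real homology, then
\begin{equation}
\label{stable}
\stsys_1(g)=\lambda_1\bigl(H_1(X,\Z)_\R,\|\cdot\|\bigr).
\end{equation}

We denote by $\Sym$ the space of real symmetric $n\times n$ matrices,
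with the norm $|H|^2=\tr(H^2)$, and we write $H(v,w)=Hv\cdot w$.

Let $R\subset\R^n$ be an irreducible root system of rank $n$ consisting
of unit vectors.  It is of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$.
Its Coxeter number $\kappa=\kappa(R)=|R|/n$ equals $n+1$, $2n-2$, $12$,
$18$ or $30$, respectively.  We refer to \cite{Hu} for the standard
facts on root systems.

\begin{lemma}
\label{roots}
The system $R$ has the following properties.
\begin{enumerate}
\item[(a)] $\frac1\kappa\sum_{v\in R}v\otimes v=I$.
\item[(b)] If $H\in\Sym$ and $H(v,v)=0$ for all $v\in R$, then $H=0$.
\item[(c)] If $\omega\neq0$, and $R',R''$ are distinct irreducible
components of the root system $R\cap\omega^\perp$, then
$\kappa(R')+\kappa(R'')\leq\kappa(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (a) and (b) are the classical eutaxy and perfection.  The
symmetric matrix in (a) commutes with the Weyl group, which acts
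irreducibly, and its trace is $n$.  For (b), let $v_1,\dots,v_m$ be the
simple roots along a path in the Dynkin diagram.  Their sum is a root,
so induction on $m$ gives $H(v_1,v_m)=0$.  Since the diagram is
connected, $H=0$.

For (c), choose a closed Weyl chamber containing $\omega$.  The simple
roots orthogonal to $\omega$ then form a base of $R\cap\omega^\perp$.
So $R'$ and $R''$ correspond to connected subdiagrams, whose ranks
satisfy $r'+r''\leq n-1$.  If $R=A_n$, both are of type $A$, and
$\kappa(R')+\kappa(R'')=r'+r''+2\leq n+1$.  In all other cases
$\kappa(R)\geq2n-2$.  Neither component can be $E_7$ or $E_8$, so each
has Coxeter number at most twice its rank.  The sum is therefore at most
$2n-2$.
\end{proof}

\section{A distance-nonincreasing map to the sphere}
\label{sphere}

\begin{definition}
Let $T\geq\frac12$.  A $T$-periodic function $\phi:\R\to\R$ is called
\emph{admissible} if for all $t,t'$ we have
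\[
\tfrac\pi6\leq\phi(t)\leq\tfrac\pi3
\qquad\text{and}\qquad
|\phi(t)-\phi(t')|\leq\pi\,|t-t'|.
\]
\end{definition}

For such a function, the continuous metric $g_\phi$ of \eqref{metric} on
$\R^3$ is invariant under the lattice
\[
\Gamma=\{(i,j,kT):\ i,j,k\in\Z,\ \ i+j+k\ \text{is even}\}.
\]
We use the same symbol for the induced metric on $\T^3=\R^3/\Gamma$.
Translations in $x$ and $y$ define a free isometric action of a 2-torus.

The lattice $\Gamma\cap\{t=0\}$ has index 2 in $\Z^2$, and $\Gamma$
projects onto the subgroup $T\Z$ of the $t$-axis.  Hence
\begin{equation}
\label{volume}
\vol_3(g_\phi)=2\int_0^T\cos\phi\,\sin\phi\,dt=\int_0^T\sin2\phi\,dt .
\end{equation}
The choice $\phi\equiv\frac\pi4$, $T=\frac1{\sqrt2}$ gives the
face-centered cubic torus, with systole $1$ and volume
$\frac1{\sqrt2}=0.70710\ldots$

\begin{lemma}
\label{antipodal}
Let $\phi$ be admissible, and let $i,j$ be odd integers.  Then every
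path in $(\R^3,g_\phi)$ from a point $P$ to $P+(i,j,0)$ has length at
least $1$.
\end{lemma}

\begin{proof}
Let $S\subset\C^2$ be the sphere of radius $\frac1\pi$ about the origin.
Define $\Psi:\R^3\to S$ by
\[
\Psi(x,y,t)=\tfrac1\pi\left(\cos\phi(t)\,e^{\sqrt{-1}\,\pi x},\
\sin\phi(t)\,e^{\sqrt{-1}\,\pi y}\right).
\]
Consider a Lipschitz path $(x(s),y(s),t(s))$, and put
$\theta(s)=\phi(t(s))$.  The squared speed of its image under $\Psi$ is,
almost everywhere,
\[
\cos^2\theta\;\dot x^2+\sin^2\theta\;\dot y^2+\pi^{-2}\,\dot\theta^2 .
\]
Since $|\dot\theta|\leq\pi|\dot t|$, the map $\Psi$ does not increase
lengths.  For odd $i$ and $j$ we have $\Psi(P+(i,j,0))=-\Psi(P)$, and
antipodal points of $S$ are at intrinsic distance $1$.
\end{proof}

\begin{proposition}
\label{systole}
Let $\phi$ be admissible and $0<p\leq\frac12$.  Suppose that both
numbers
\begin{equation}
\label{ell}
\ell_1=p+\int_0^T\!\sqrt{1-\frac{p^2}{\cos^2\phi}}\;dt,
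\qquad
\ell_2=p+\int_0^T\!\sqrt{1-\frac{p^2}{\sin^2\phi}}\;dt
\end{equation}
are at least $1$.  Then $\pisys_1(g_\phi)=1$.
\end{proposition}

\begin{proof}
The straight segment from $P$ to $P+(1,1,0)$ has length $1$, so the
systole is at most $1$.  Conversely, a noncontractible loop lifts to a
path from some point $P$ to $P+(i,j,kT)$, where $(i,j,kT)$ is a nonzero
element of $\Gamma$.  Reversing the loop if necessary, we assume
$k\geq0$.

If $k\geq2$, the length is at least $2T\geq1$, because
$g_\phi\geq dt^2$.

If $k=0$, then $i$ and $j$ have the same parity.  When they are odd,
Lemma~\ref{antipodal} applies.  When they are even, one of them has
absolute value at least $2$.  The length is then at least $1$, because
$g_\phi\geq\frac14(dx^2+dy^2)$.

If $k=1$, then $i+j$ is odd, so $i$ and $j$ do not both vanish.  Suppose
$i\neq0$.  Since $\cos\phi\geq\frac12\geq p$, we can define a $C^1$
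function
\[
f(x,y,t)={\rm sign}(i)\,p\,x+\int_0^t\sqrt{1-\frac{p^2}{\cos^2\phi(s)}}\;ds .
\]
Its differential has norm $1$ with respect to $g_\phi$.  Hence the
length of the path is at least
\[
f(P+(i,j,T))-f(P)=p\,(|i|-1)+\ell_1\geq1 .
\]
If $j\neq0$, the same argument applies with $y$, $\sin\phi$, $\ell_2$ in
place of $x$, $\cos\phi$, $\ell_1$.
\end{proof}

\begin{remark}
On an interval where $\phi=\frac\pi6$ or $\phi=\frac\pi3$, the metric is
flat, and the horizontal 2-tori are Loewner's hexagonal tori.  On an
interval where $\phi'=\pm\pi$, the map $\Psi$ induces an isometry onto a
region of the round $\R P^3$ of systole $1$.

If $\phi$ takes both extreme values, then the classes $(1,3,0)$ and
$(3,1,0)$ contain horizontal loops of length $\sqrt3$, lying at
different levels.  Their sum is $4\cdot(1,1,0)$, so that
$\stsys_1(g_\phi)\leq\frac{\sqrt3}2$.  This explains why
Theorem~\ref{main} is compatible with Theorem~\ref{gromov}.
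\end{remark}

\section{An averaging inequality}
\label{averaging}

This section and the next prepare the proof of Theorem~\ref{local}.  We
write $\langle f\rangle$ for the mean value of a function on $\R^n/L$
with respect to Lebesgue measure.  Loewner's argument averages over a
family of parallel straight loops.  We average over the image of such a
family under a diffeomorphism close to the identity.

\begin{lemma}
\label{loops}
Let $g=g_0+h$ be a metric on $\R^n/L$ with $\pisys_1(g)\geq1$, and let
$v\in L$ be a unit vector.  Let $Y$ be a smooth vector field on
$\R^n/L$, and assume $|h|,|DY|\leq\delta\leq\frac12$ everywhere.  Then
\begin{equation}
\label{loopineq}
\begin{aligned}
\langle h(v,v)\rangle\geq{}&
\bigl\langle h(v,v)\dv Y-2h(v,\partial_vY)-|\partial_vY|^2\bigr\rangle\\
&-C\delta\,\langle|DY|^2\rangle ,
\end{aligned}
\end{equation}
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
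The map $x\mapsto x-Y(x)$ is a diffeomorphism of $\R^n$ commuting with
$L$.  Let $\Phi$ be its inverse, and set
\[
A=DY,\qquad w=(I-A)^{-1}v,\qquad \rho=\det(I-A).
\]
For each $x$, the path $s\mapsto\Phi(x+sv)$, $0\leq s\leq1$, is an
integral curve of $w$ with total displacement $v$.  It projects to a
noncontractible loop, so the integral of $g(w,w)$ along it is at least
$1$.  The map $\Phi$ pushes Lebesgue measure forward to the measure of
density $\rho$.  Averaging over $x$, we therefore obtain
\[
\langle\rho\rangle=1,\qquad\langle\rho\,w\rangle=v,\qquad
\langle\rho\,g(w,w)\rangle\geq1 .
\]
The two equalities give
$\langle\rho|w|^2\rangle=1+\langle\rho|w-v|^2\rangle$.  Hence
\[
\bigl\langle\rho\,|w-v|^2+\rho\,h(w,w)\bigr\rangle\geq0 .
\]
Now substitute $w=v+\partial_vY+O(|A|^2)$ and $\rho=1-\dv Y+O(|A|^2)$.
The expression being averaged becomes
\[
|\partial_vY|^2+h(v,v)+2h(v,\partial_vY)-h(v,v)\dv Y
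+O\bigl((|h|+|A|)\,|A|^2\bigr),
\]
which proves \eqref{loopineq}.
\end{proof}

\section{A positive quadratic form}
\label{form}

Let $R$ and $\kappa$ be as in Lemma~\ref{roots}.  For $H\in\Sym$,
$v\in R$, $y\in\R^n$ and a unit vector $\omega$, set
\begin{align*}
V(H)&=\tfrac14(\tr H)^2-\tfrac12|H|^2,\\
B_\omega H&=H\omega-\tfrac12(\tr H)\,\omega,\\
q_v(\omega,H,y)&=H(v,v)\,(\omega\cdot y)-2(\omega\cdot v)\,H(v,y)
-(\omega\cdot v)^2|y|^2 .
\end{align*}
The form $V$ is the quadratic term in the expansion of the volume
element,
\begin{equation}
\label{det}
2\sqrt{\det(I+H)}=2+\tr H+V(H)+O(|H|^3).
\end{equation}
For a Fourier mode with frequency in the direction $\omega$, the form
$q_v$ is the main term on the right of \eqref{loopineq}, while
$B_\omega H=0$ is the linearized condition for the coordinates to be
harmonic.

\begin{proposition}
\label{positive}
There are constants $K,\mu>0$ and smooth odd maps
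$S_v:S^{n-1}\to{\rm Hom}(\Sym,\R^n)$, $v\in R$, such that
\begin{equation}
\label{coercive}
V(H)+\frac1\kappa\sum_{v\in R}q_v\bigl(\omega,H,S_v(\omega)H\bigr)
+K|B_\omega H|^2\geq\mu|H|^2
\end{equation}
for all $\omega\in S^{n-1}$ and all $H\in\Sym$.
\end{proposition}

We first treat a single direction $\omega$.  Put
$R^0=R\cap\omega^\perp$ and $R^1=R\setminus R^0$, and define
\[
z_v(H)=Hv-\frac{H(v,v)}{2\,\omega\cdot v}\,\omega\quad(v\in R^1),
\qquad
Q(H)=V(H)+\frac1\kappa\sum_{v\in R^1}|z_v(H)|^2 .
\]

\begin{lemma}
\label{onedirection}
Suppose that $H\neq0$, that $B_\omega H=0$, and that $H(v,v)=0$ for all
$v\in R^0$.  Then $Q(H)>0$.
\end{lemma}

\begin{proof}
Let $\eta=H\omega-\frac12H(\omega,\omega)\,\omega$.  Then
\[
H=G+\omega\otimes\eta+\eta\otimes\omega,\qquad\text{where } G\omega=0 .
\]
We have $G\neq0$, since otherwise $\eta=B_\omega H=0$ and $H=0$.  Also
$G(v,v)=H(v,v)=0$ for $v\in R^0$.

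We claim that $Q(H)=Q(G)$.  Direct computation gives
\[
V(H)=V(G)+(\tr G)(\omega\cdot\eta)-|\eta|^2,
\qquad
z_v(H)=z_v(G)+(\omega\cdot v)\,\eta .
\]
By Lemma~\ref{roots}(a), and because $\omega\cdot v$ and $G(v,v)$ vanish
on $R^0$,
\[
\frac1\kappa\sum_{v\in R^1}(\omega\cdot v)^2=1,
\qquad
\frac1\kappa\sum_{v\in R^1}(\omega\cdot v)\,z_v(G)=-\tfrac12(\tr G)\,\omega .
\]
Therefore
\[
\frac1\kappa\sum_{v\in R^1}|z_v(H)|^2
=\frac1\kappa\sum_{v\in R^1}|z_v(G)|^2-(\tr G)(\omega\cdot\eta)+|\eta|^2,
\]
and the claim follows.

Let $R_1,\dots,R_r$ be the irreducible components of $R^0$, where $r=0$
is allowed.  Let $P_i$ be the orthogonal projection to the span of
$R_i$, and let $m_i=\kappa(R_i)/\kappa$.  Put $P_0=I-P_1-\dots-P_r$ and
$m_0=0$.  Lemma~\ref{roots}(a), applied to $R$ and to each $R_i$, gives
\[
\frac1\kappa\sum_{v\in R^1}v\otimes v=\sum_{i=0}^r(1-m_i)P_i .
\]
In particular $m_i\leq1$ for all $i$, and
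\[
\frac1\kappa\sum_{v\in R^1}|Gv|^2-\tfrac12|G|^2
=\frac12\sum_{i,j=0}^r(1-m_i-m_j)\,|P_iGP_j|^2 ,
\]
where $|\cdot|$ is the Hilbert-Schmidt norm.  Since $Gv$ is orthogonal
to $\omega$, we arrive at
\begin{equation}
\label{sumsquares}
\begin{aligned}
Q(G)=\tfrac14(\tr G)^2
&+\frac12\sum_{i,j=0}^r(1-m_i-m_j)\,|P_iGP_j|^2\\
&+\frac1{4\kappa}\sum_{v\in R^1}\frac{G(v,v)^2}{(\omega\cdot v)^2}.
\end{aligned}
\end{equation}
For $i=j\geq1$ we have $P_iGP_i=0$, by Lemma~\ref{roots}(b) applied to
$R_i$.  For distinct $i,j\geq1$ we have $m_i+m_j\leq1$ by
Lemma~\ref{roots}(c), and the same inequality holds when $i$ or $j$ is
zero.  So the first sum in \eqref{sumsquares} is nonnegative.  The
second sum is positive, by Lemma~\ref{roots}(b) applied to $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{positive}]
Fix $\omega$ and $K>0$, and define linear maps
\[
S_vH=-\frac{z_v(H)}{\omega\cdot v}\quad(v\in R^1),
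\qquad
S_vH=\kappa K\,H(v,v)\,\omega\quad(v\in R^0).
\]
Then $q_v(\omega,H,S_vH)$ equals $|z_v(H)|^2$ in the first case and
$\kappa KH(v,v)^2$ in the second.  The left side of \eqref{coercive}
becomes $Q(H)+KN(H)$, where
\[
N(H)=|B_\omega H|^2+\sum_{v\in R^0}H(v,v)^2 .
\]
On the unit sphere of $\Sym$, the function $N$ is positive on the
compact set $\{Q\leq0\}$, by Lemma~\ref{onedirection}.  Hence $Q+KN$ is
positive definite for large $K$.

Keep these maps $S_v$ and this $K$ fixed.  By continuity,
\eqref{coercive} holds with some $\mu>0$ for all directions in a
neighborhood of $\omega$.  Cover $S^{n-1}$ by finitely many such
neighborhoods, and take the largest $K$ and the smallest $\mu$.  The
function $q_v$ is concave in $y$.  So a smooth partition of unity
combines the local choices into smooth maps $S_v(\omega)$ satisfying
\eqref{coercive} everywhere.

Finally, $q_v(-\omega,H,y)=q_v(\omega,H,-y)$ and
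$B_{-\omega}=-B_\omega$.  Thus the maps $-S_v(-\omega)$ also satisfy
\eqref{coercive}.  By concavity, so do the odd maps
$\frac12(S_v(\omega)-S_v(-\omega))$.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{local}}
\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Put
\[
\tau=0.2233,\qquad T=2\tau+\tfrac13,\qquad p=\tfrac1{\sqrt7}.
\]
Define $\phi$ on $[0,\frac T2]=[0,\tau+\frac16]$ by
\[
\phi(t)=
\begin{cases}
\frac\pi6, & 0\leq t\leq\tau,\\[2pt]
\frac\pi6+\pi(t-\tau), & \tau\leq t\leq\tau+\frac16,
\end{cases}
\]
and extend it to $\R$ by the rule $\phi(t+\frac T2)=\frac\pi2-\phi(t)$.
This function is admissible.  By \eqref{volume},
\begin{equation}
\label{volbound}
\vol_3(g_\phi)=\sqrt3\,\tau+\frac2\pi\int_{\pi/6}^{\pi/3}\sin2\theta\,d\theta
=\sqrt3\,\tau+\frac1\pi<0.70508 .
\end{equation}

The shift by $\frac T2$ interchanges $\cos\phi$ and $\sin\phi$.  So the
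two numbers in \eqref{ell} coincide, and
\begin{equation}
\label{ellvalue}
\ell_1=\ell_2=\frac1{\sqrt7}
+\tau\left(\sqrt{\frac37}+\sqrt{\frac{17}{21}}\right)+\frac2\pi\,J,
\end{equation}
where
\[
J=\int_{\pi/6}^{\pi/3}\sqrt{1-\frac{p^2}{\sin^2\theta}}\;d\theta .
\]
This integral is elementary.  Let
$z=\sqrt{\sin^2\theta-p^2}\,/\cos\theta$, so that the integrand is
$z\cot\theta$.  We have
\[
1+z^2=\frac{1-p^2}{\cos^2\theta},\quad
p^2+z^2=(1-p^2)\tan^2\theta,\quad
z\,\frac{dz}{d\theta}=(1-p^2)\frac{\sin\theta}{\cos^3\theta}.
\]
Consequently
\[
\frac d{d\theta}\left(\arctan z-p\arctan\frac zp\right)
=\frac{(1-p^2)\,z^2}{(1+z^2)(p^2+z^2)}\,\frac{dz}{d\theta}
=z\cot\theta .
\]
At the endpoints, $z=\sqrt{1/7}$ and $z=\sqrt{17/7}$.  Thus
\begin{align*}
J&=\arctan\sqrt{\frac{17}7}-\arctan\frac1{\sqrt7}
-\frac1{\sqrt7}\left(\arctan\sqrt{17}-\frac\pi4\right)\\
&>1.00028-0.36137-0.20693=0.43198 .
\end{align*}
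Estimating the three terms of \eqref{ellvalue} in turn, we get
\begin{equation}
\label{ellbound}
\ell_1=\ell_2>0.37796+0.34709+0.27500>1 .
\end{equation}
By Proposition~\ref{systole}, $\pisys_1(g_\phi)=1$.  By
\eqref{volbound}, the systolic ratio of $g_\phi$ exceeds
$1/0.70508>1.418$.

It remains to make the metric analytic.  The convolution of $\phi$ with
a Gaussian probability density is real-analytic and $T$-periodic.  It is
admissible, since averaging preserves both the bounds and the Lipschitz
constant.  As the variance tends to zero, the convolution converges
uniformly to $\phi$.  For small variance, the strict inequalities
$\vol_3<0.70508$ and $\ell_1,\ell_2>1$ therefore persist, and
Proposition~\ref{systole} applies to the smoothed metric.  This proves
\eqref{mainineq}.
\end{proof}

\begin{remark}
Five decimals are needed only for the constant $1.418$.  Every $\tau$
between $0.2233$ and $0.2244$ gives a counterexample to
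\eqref{question}.  For instance, $\tau=0.224$ gives
$\ell_1=\ell_2>1.001$ and $\vol_3<0.7063<\frac1{\sqrt2}$.
\end{remark}

In the next proof we expand functions on $\R^n/L$ in Fourier series
$f=\sum_\xi f_\xi\,e^{i\xi\cdot x}$, where $\xi\in2\pi L^*$.  We use the
following standard fact \cite{CZ}, \cite[Chapter~VI, \S5]{St}.  If $m$
is a smooth function on $S^{n-1}$, then the multiplier
\begin{equation}
\label{multiplier}
f\longmapsto\sum_{\xi\neq0}m(\xi/|\xi|)\,f_\xi\,e^{i\xi\cdot x}
\end{equation}
is bounded on $L^2$, and on $C^\alpha$ for $0<\alpha<1$.

\begin{proof}[Proof of Theorem~\ref{local}]
Scale $L$ so that $\lambda_1(L)=1$, and let $R\subset L$ be an
irreducible root system of rank $n$ consisting of unit vectors.  The
letter $C$ will denote constants depending only on $L$, $R$ and
$\alpha$.  Since $|\pisys_1(g)-1|\leq C\epsilon$, we may rescale $g$ and
assume
\[
\pisys_1(g)=1,\qquad\|g-g_0\|_{C^\alpha}\leq C\epsilon .
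\]
We must show that $\vol_n(g)\geq\vol_n(g_0)$, with equality only if $g$
is isometric to $g_0$.

\emph{Step 1: the Abel-Jacobi map.}
Let $\sigma=\sqrt{\det g}\;g^{-1}$.  Let $dx_j+du_j$ be the
$g$-harmonic form cohomologous to $dx_j$, so that
$\dv\bigl(\sigma(e_j+\nabla u_j)\bigr)=0$.  In terms of the Euclidean
Laplacian, this reads
\[
\nabla u_j=-\nabla\Delta^{-1}\dv\bigl((\sigma-I)(e_j+\nabla u_j)\bigr).
\]
The entries of $\nabla\Delta^{-1}\dv$ are of the form
\eqref{multiplier}.  Hence
$\|\nabla u_j\|_{C^\alpha}\leq C\epsilon\,(1+\|\nabla u_j\|_{C^\alpha})$,
and so $\|\nabla u_j\|_{C^\alpha}\leq C\epsilon$ for small $\epsilon$.
The Abel-Jacobi map $x\mapsto x+(u_1(x),\dots,u_n(x))$ is therefore a
diffeomorphism of the torus, and its differential is $C\epsilon$-close
to $I$ in $C^\alpha$.  Replace $g$ by its image under this
diffeomorphism.  We then have
\[
g=g_0+h,\qquad\|h\|_{C^\alpha}\leq C\epsilon,\qquad\dv\sigma=0,
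\]
where $\sigma$ now refers to the new metric.

Write $\sigma=I-h+\frac12(\tr h)I+r$, where $|r|\leq C|h|^2$.  For
$\xi\neq0$ put $\omega=\xi/|\xi|$.  The equation $\dv\sigma=0$ says that
$B_\omega h_\xi=r_\xi\,\omega$.  By Parseval's identity,
\begin{equation}
\label{gauge}
\sum_{\xi\neq0}|B_\omega h_\xi|^2\leq\langle|r|^2\rangle
\leq C\epsilon^2\langle|h|^2\rangle .
\end{equation}

\emph{Step 2: the volume.}
Set $\bar h=\langle h\rangle$, $\tilde h=h-\bar h$ and
$E=\langle|\tilde h|^2\rangle$.  Then
$\langle|h|^2\rangle=|\bar h|^2+E$ and
$\langle V(h)\rangle=V(\bar h)+\langle V(\tilde h)\rangle$, while
$|\bar h|\leq C\epsilon$.  Let
\[
D=2\,\frac{\vol_n(g)}{\vol_n(g_0)}-2 .
\]
Averaging \eqref{det}, we find
\begin{equation}
\label{D}
D\geq\tr\bar h+\langle V(\tilde h)\rangle-C\epsilon\,(|\bar h|+E).
\end{equation}

\emph{Step 3: straight loops.}
Lemma~\ref{loops} with $Y=0$ shows that $\bar h(v,v)\geq0$ for all
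$v\in R$.  By Lemma~\ref{roots}(a),
$\tr\bar h=\frac1\kappa\sum_{v}|\bar h(v,v)|$.  By
Lemma~\ref{roots}(b), the right side defines a norm on $\Sym$.  So
$\tr\bar h\geq\nu|\bar h|$ for a constant $\nu=\nu(R)>0$, as in
Voronoi's argument.  Since $V(H)\geq-\frac12|H|^2$, inequality \eqref{D}
gives
\begin{equation}
\label{D1}
D\geq\nu|\bar h|-\tfrac12E-C\epsilon\,(|\bar h|+E).
\end{equation}

\emph{Step 4: deformed loops.}
Take the maps $S_v$ of Proposition~\ref{positive}, extended
complex-linearly, and define
\[
Y_v=\sum_{\xi\neq0}\frac1{i|\xi|}\,\bigl(S_v(\omega)h_\xi\bigr)\,e^{i\xi\cdot x}.
\]
This field is smooth, and it is real because $S_v$ is odd.  The matrix
$DY_v$ is obtained from $h$ by multipliers of the form
\eqref{multiplier}.  Hence
\[
\sup|DY_v|\leq C\epsilon,\qquad\langle|DY_v|^2\rangle\leq CE .
\]
The Fourier coefficients of $\dv Y_v$ and $\partial_vY_v$ are
$\omega\cdot S_v(\omega)h_\xi$ and $(\omega\cdot v)\,S_v(\omega)h_\xi$.
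Apply Lemma~\ref{loops} to each $Y_v$, sum over $v\in R$, and use
Parseval's identity.  The result is
\begin{multline*}
\tr\bar h+\langle V(\tilde h)\rangle\\
\geq\sum_{\xi\neq0}\sum_{H}\left(V(H)+\frac1\kappa\sum_{v\in R}
q_v\bigl(\omega,H,S_v(\omega)H\bigr)\right)-C\epsilon E,
\end{multline*}
where the sum over $H$ has the two terms $H={\rm Re}\,h_\xi$ and
$H={\rm Im}\,h_\xi$.  By \eqref{coercive} and \eqref{gauge}, the double
sum is at least $\mu E-C\epsilon^2\langle|h|^2\rangle$.  So \eqref{D}
gives
\begin{equation}
\label{D2}
D\geq\mu E-C\epsilon\,(|\bar h|+E).
\end{equation}

Adding $\mu$ times \eqref{D1} to \eqref{D2}, we obtain
\[
(1+\mu)\,D\geq\mu\nu\,|\bar h|+\tfrac\mu2\,E-C\epsilon\,(|\bar h|+E).
\]
For small $\epsilon$ the right side is positive unless $h=0$.  This
proves \eqref{localineq}, together with the statement on equality.
\end{proof}

\begin{thebibliography}{CKu}

\bibitem[AB]{AB} A.~Abbondandolo, G.~Benedetti, On the local systolic
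optimality of Zoll contact forms, \emph{Geom. Funct. Anal.} \textbf{33}
(2023), 299--363.

\bibitem[APB]{APB} J.~C.~\'Alvarez Paiva, F.~Balacheff, Contact geometry
and isosystolic inequalities, \emph{Geom. Funct. Anal.} \textbf{24}
(2014), 648--669.

\bibitem[Bav]{Bav} C.~Bavard, In\'egalit\'e isosystolique pour la
bouteille de Klein, \emph{Math. Ann.} \textbf{274} (1986), 439--441.

\bibitem[BI94]{BI94} D.~Burago, S.~Ivanov, Riemannian tori without
conjugate points are flat, \emph{Geom. Funct. Anal.} \textbf{4} (1994),
259--269.

\bibitem[BI95]{BI95} D.~Burago, S.~Ivanov, On asymptotic volume of tori,
\emph{Geom. Funct. Anal.} \textbf{5} (1995), 800--808.

\bibitem[CZ]{CZ} A.~P.~Calder\'on, A.~Zygmund, Singular integrals and
periodic functions, \emph{Studia Math.} \textbf{14} (1954), 249--271.

\bibitem[CKu]{CKu} H.~Cohn, A.~Kumar, Optimality and uniqueness of the
Leech lattice among lattices, \emph{Ann. of Math.} \textbf{170} (2009),
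1003--1050.

\bibitem[CS]{CS} J.~H.~Conway, N.~J.~A.~Sloane, \emph{Sphere packings,
lattices and groups}, third edition, Springer, 1999.

\bibitem[CK]{CK} C.~Croke, M.~Katz, Universal volume bounds in
Riemannian manifolds, \emph{Surveys in Differential Geometry} VIII
(2003), 109--137; arXiv:math/0302248.

\bibitem[DW]{DW} M.~Dutour Sikiri\'c, W.~van Woerden, The lattice
packing problem in dimension 9 by Voronoi's algorithm,
arXiv:2508.20719.

\bibitem[EL1]{EL1} C.~El Mir, J.~Lafontaine, Sur la g\'eom\'etrie
systolique des vari\'et\'es de Bieberbach, \emph{Geom. Dedicata}
\textbf{136} (2008), 95--110; arXiv:0804.1419.

\bibitem[EL2]{EL2} C.~El Mir, J.~Lafontaine, The systolic constant of
orientable Bieberbach 3-manifolds, \emph{Ann. Fac. Sci. Toulouse Math.}
\textbf{22} (2013), 623--648; arXiv:0912.3894.

\bibitem[Gr83]{Gr1} M.~Gromov, Filling Riemannian manifolds,
\emph{J. Differential Geom.} \textbf{18} (1983), 1--147.

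\bibitem[Gr99]{Gr3} M.~Gromov, \emph{Metric structures for Riemannian
and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

\bibitem[Gu]{Gu} L.~Guth, Systolic inequalities and minimal
hypersurfaces, \emph{Geom. Funct. Anal.} \textbf{19} (2010),
1688--1692; arXiv:0903.5299.

\bibitem[Hu]{Hu} J.~E.~Humphreys, \emph{Reflection groups and Coxeter
groups}, Cambridge University Press, 1990.

\bibitem[IK]{IK} S.~Ivanov, M.~Katz, Generalized degree and optimal
Loewner-type inequalities, \emph{Israel J. Math.} \textbf{141} (2004),
221--233.

\bibitem[Na]{Na} K.~Nakamura, On isosystolic inequalities for $T^n$,
$\R P^n$, and $M^3$, arXiv:1306.1617.

\bibitem[Pu]{Pu} P.~M.~Pu, Some inequalities in certain nonorientable
Riemannian manifolds, \emph{Pacific J. Math.} \textbf{2} (1952), 55--71.

\bibitem[St]{St} E.~M.~Stein, \emph{Harmonic analysis: real-variable
methods, orthogonality, and oscillatory integrals}, Princeton University
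Press, 1993.

\bibitem[Vo]{Vo} G.~Voronoi, Sur quelques propri\'et\'es des formes
quadratiques positives parfaites, \emph{J. Reine Angew. Math.}
\textbf{133} (1908), 97--178.

\end{thebibliography}

\end{document}
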